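\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,tikz}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{conv*}{Convention}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Coker}{Coker}
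\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}

\title[Margolis homology and constant Jordan type]{Margolis homology and modules of constant Jordan type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Let $M$ be a module of constant Jordan type, with $a_i$ blocks of length $i$, over an elementary abelian $p$-group of rank $r\geq 2$. We attach to $M$ some vector bundles with a square-zero operator and estimate their Margolis homology. We find that $a_{i-1}+a_{i+1}\geq r-1$ whenever $1<i<p$ and $a_i\neq 0$, and that a multiple of $p$ lies between $\sum_{l>j}a_l$ and $\sum_{l\geq j}a_l$ whenever $a_j\leq r-2$. Conjectures of Suslin, of Rickard, and of Carlson, Friedlander and Pevtsova are special cases. We also determine, in every rank, which stable Jordan types with fewer than $p$ blocks occur.
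\end{abstract}

\maketitle
\tableofcontents

\begin{conv*}
The ground field $k$ is algebraically closed and $r\geq 2$. The characteristic of $k$ is $p>0$ in statements about groups, and is arbitrary elsewhere.
\end{conv*}

\section{Introduction}\label{sec:intro}

Modules of constant Jordan type were introduced by Carlson, Friedlander and Pevtsova \cite{CFP}. They include the endotrivial modules, they are closed under tensor products, summands and Heller shifts, and they give rise to vector bundles on projective space \cite{FP}, \cite{BP}. The central case is that of an elementary abelian $p$-group $E=\langle g_1,\dots,g_r\rangle$ of rank $r$, which is the subject of Benson's book \cite{Bbook}. With $X_\alpha=g_\alpha-1$, its group algebra is
\[ kE=k[X_1,\dots,X_r]/(X_1^p,\dots,X_r^p). \]
The definition uses only these commuting operators.

\begin{defn}[\cite{CFP}, \cite{Bbook}]\label{defn:cjt}
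A \emph{module} is a finite dimensional vector space $M$ with commuting nilpotent operators $X_1,\dots,X_r$. It has \emph{constant Jordan type} if the Jordan form of
\[ N_x:=x_1X_1+\dots+x_rX_r \]
is the same for all nonzero $x\in k^r$.
\end{defn}

\begin{notn}
We write $a_i$ for the number of Jordan blocks of length $i$, and
\[ n_j:=\sum_{l>j}a_l. \]
The Jordan type of a $kE$-module is written $[p]^{a_p}\cdots[1]^{a_1}$. Its \emph{stable} Jordan type is obtained by omitting the blocks of length $p$.
\end{notn}

The first question about these modules is which Jordan types occur \cite[\S 9]{CFP}. The known examples obey rules which have resisted proof. The following three are discussed in \cite[\S 9]{CFP}, \cite{BRickard} and \cite{Bbook}. In each of them, $M$ is a $kE$-module of constant Jordan type.

\begin{conj}[Suslin]\label{conj:S}
If $1<i<p$ and $a_i\neq 0$, then $a_{i-1}\neq 0$ or $a_{i+1}\neq 0$.
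\end{conj}

\begin{conj}[Carlson--Friedlander--Pevtsova]\label{conj:CFP}
If $p\geq 5$ and the stable Jordan type is $[2][1]^b$, then $b\geq r-1$.
\end{conj}

\begin{conj}[Rickard]\label{conj:R}
If $j\geq 1$ and $a_j=0$, then $p$ divides $n_j$.
\end{conj}

Several cases are known. Benson used exterior and symmetric powers to exclude the stable types $[i]$ with $2\leq i\leq p-2$ \cite{Bone}, and Baland found restrictions on stable types with two blocks \cite{Baland}. By means of Chern classes, Benson showed that if the nonprojective blocks have total length at most $\min(r-1,p-2)$, then they all have length one \cite{Bsmall}. In the situation of Conjecture~\ref{conj:CFP}, this gives $b\geq\min(r-2,p-3)$. He also proved the case $j=1$ of Rickard's conjecture \cite{BRickard}. We are not aware of an earlier proof of any of the three conjectures in full.

In this paper we prove all three, in a stronger form. Our main result, Theorem~\ref{thm:main}, says that
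\begin{equation}\label{eq:A}
1<i<p,\quad a_i\neq 0 \quad\Longrightarrow\quad a_{i-1}+a_{i+1}\geq r-1,
\end{equation}
and that
\begin{equation}\label{eq:B}
a_j\leq r-2\quad\Longrightarrow\quad n_j(n_j+1)\cdots(n_j+a_j)\equiv 0 \pmod p.
\end{equation}
The constants $r-1$ and $r-2$ are best possible (see Example~\ref{ex:sharp}). Conjectures~\ref{conj:S} and~\ref{conj:CFP} are contained in \eqref{eq:A}, and Conjecture~\ref{conj:R} is the case $a_j=0$ of \eqref{eq:B}.

The method has a parallel in the calculation of the $P_2^1$ Margolis homology of $\mathit{tmf}$ by Bhattacharya, Bobkova and Thomas \cite{BBT}, though none of their theorems is needed. The \emph{Margolis homology} of a square-zero operator is its kernel modulo its image. The coproduct of $P_2^1$ has a cross term $Q_1\otimes Q_1$. In \cite{BBT} a length filtration turns this term into a differential, and the calculation is reduced to tensor powers of the two-cell module $A=\Lambda(Q_1)$. If we write $A=\mathbb{F}_2[\epsilon]/(\epsilon^2)$, then $P_2^1$ acts on $A\otimes M$ as
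\[ 1\otimes P_2^1+\epsilon\otimes Q_1. \]
Thus tensoring with $A$ moves one operator infinitesimally in the direction of another. For a module of constant Jordan type such a motion changes nothing, so the length spectral sequence must collapse (Lemma~\ref{lem:collapse}).

We then cut $M$ into building blocks $\cA_j$ and $\cB_i$. These are vector bundles on which $N_x$ squares to zero, and their Margolis homology has rank $a_j$ and $a_{i-1}+a_{i+1}$ respectively. We obtain \eqref{eq:B} from $\cA_j$, by letting the symmetric group act on tensor powers. We obtain \eqref{eq:A} from $\cB_i$, by combining the collapse with a cohomological dimension argument modeled on one of Lazarsfeld \cite{Laz}. A reader who wants only the conjectures of Suslin and Rickard can stop at Remark~\ref{rem:elementary}.

\subsection*{Motivation I - The realization problem}
For stable types with fewer than $p$ blocks, \eqref{eq:B} turns out to be the only obstruction. This solves the realization problem for such types in every rank (Theorem~\ref{thm:class}). We also list the stable types with at most $r$ blocks (Corollary~\ref{cor:few}), which completes the study of two blocks begun in \cite{Baland}. We do not solve the realization problem for arbitrarily many blocks, where other patterns appear (Example~\ref{ex:island}).

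\subsection*{Motivation II - Linear spaces of matrices}
Westwick \cite{Westwick} proved that a linear space of complex $m\times n$ matrices, whose nonzero members all have rank $d>0$, has dimension at most $m+n-2d+1$. Such a space defines a module of constant Jordan type $[2]^d[1]^{m+n-2d}$. Our arguments work in any characteristic, and Westwick's bound is the inequality in \eqref{eq:A} for this module. In characteristic zero we find all the Jordan types allowed by Definition~\ref{defn:cjt} (Theorem~\ref{thm:zero}).

\subsection*{Organization of the paper}
Section~\ref{sec:length} sets up the length spectral sequence and constructs the building blocks. Section~\ref{sec:margolis} contains two estimates for Margolis homology, and ends with the proof of Theorem~\ref{thm:main}. Section~\ref{sec:types} treats the realization problem and modules whose Jordan type is not constant.

\section{Action of $X_\alpha$ and the length spectral sequence}\label{sec:length}

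Let $Y=\Aff^r\setminus\{0\}$, with coordinates $x_1,\dots,x_r$ and structure sheaf $\OO$. Since $Y$ is reduced, a map of vector bundles on $Y$ vanishes if it vanishes on each fiber. If it has the same rank on every fiber, then its kernel and image are subbundles and can be computed fiberwise.

\begin{defn}\label{defn:bundle}
An \emph{operator bundle} is a vector bundle $\GG$ on $Y$ with commuting endomorphisms $X_1,\dots,X_r$. We set $N:=\sum_\alpha x_\alpha X_\alpha$. We call $\GG$ a \emph{Margolis bundle} if $N^2=0$ and $N$ has constant rank. Its \emph{top} and its \emph{Margolis homology} are then the operator bundles
\[ \TT(\GG):=\frac{\GG}{\Ker N},\qquad \MM(\GG):=\frac{\Ker N}{\Ima N}. \]
A Margolis bundle is \emph{inert} if $X_\alpha N=0$ for all $\alpha$.
\end{defn}

Morphisms of operator bundles are required to commute with the $X_\alpha$. On an inert bundle, each $X_\alpha$ kills $\Ima N$ and takes values in $\Ker N$.

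For the rest of this section, $M$ is a module of constant Jordan type. The trivial bundle $M\otimes\OO$ is an operator bundle, and $N$ acts on its fiber at $x$ as $N_x$. All powers of $N$ have constant rank, so
\[ K^u:=\Ker N^u,\qquad I^v:=\Ima N^v\qquad (u,v\geq 0) \]
are subbundles. So is $K^u\cap I^v$, being the kernel of the surjection $N^u\colon I^v\to I^{u+v}$. All of them are preserved by the $X_\alpha$.

\begin{notn}\label{notn:position}
Choose a Jordan basis for $N_x$. If $m$ generates a block of length $u+v$, where $u\geq 1$ and $v\geq 0$, we say that the basis vector $N_x^vm$ has \emph{position} $(u,v)$. There are $a_{u+v}$ basis vectors in this position. The fiber of $K^u\cap I^v$ at $x$ is spanned by the positions $(u',v')$ with $u'\leq u$ and $v'\geq v$. The operator $N_x$ kills position $(1,v)$, and carries position $(u,v)$ bijectively to position $(u-1,v+1)$ when $u\geq 2$.
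\end{notn}

Fix $x\in Y$, an index $\alpha$ and an integer $i\geq 1$. Let $A=k[\epsilon]/(\epsilon^2)$, and consider the operator $P=1\otimes N_x+\epsilon\otimes X_\alpha$ on $A\otimes M$. Since $X_\alpha$ commutes with $N_x$,
\begin{equation}\label{eq:cartan}
P^i=1\otimes N_x^i+i\,\epsilon\otimes X_\alpha N_x^{i-1}.
\end{equation}
Give $1\in A$ length one and $\epsilon$ length zero. This filters the two-term complex
\[ A\otimes M\xrightarrow{\;P^i\;}A\otimes M, \]
and the second term of \eqref{eq:cartan} vanishes on the associated graded complex. The resulting \emph{length spectral sequence} has
\[ E_1=A\otimes(\Ker N_x^i\oplus\Coker N_x^i). \]
Its only possible differential is
\begin{equation}\label{eq:d1}
d_1(1\otimes m)=\epsilon\otimes[\,iX_\alpha N_x^{i-1}m\,]\in\epsilon\otimes\Coker N_x^i,\qquad m\in\Ker N_x^i.
\end{equation}

\begin{lem}\label{lem:collapse}
The differential \eqref{eq:d1} is zero. If $i\neq 0$ in $k$, then
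\[ X_\alpha(K^1\cap I^{i-1})\subset K^1\cap I^i. \]
\end{lem}

\begin{proof}
Let $m\in\Ker N_x^i$. Since $K^i$ is a subbundle, $m$ extends to a section of $K^i$ near $x$. Restrict this section to the $A$-valued point of $Y$ obtained by adding $\epsilon$ to the coordinate $x_\alpha$. There $N$ becomes $P$, so we get an element $1\otimes m+\epsilon\otimes m'$ which is killed by $P^i$. By \eqref{eq:cartan},
\[ iX_\alpha N_x^{i-1}m=-N_x^im'. \]
This proves the first claim. Every vector in the fiber of $K^1\cap I^{i-1}$ at $x$ has the form $N_x^{i-1}m$ with $m\in \Ker N_x^i$, so the second claim follows on dividing by $i$.
\end{proof}

\begin{rem}
For $i=1$, the lemma is the classical fact that every matrix in a linear space of matrices of constant rank maps the kernel of a nonzero member into the image of that member; compare \cite{Flanders}. The subquotients of $M\otimes\OO$ corresponding to a single position are the bundles studied in \cite{BP}. Our building blocks retain several adjacent positions.
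\end{rem}

\begin{defn}
For $j\geq 1$ and $i\geq 2$, define the operator bundles
\[ \cA_j:=\frac{K^{j+1}}{K^{j-1}},\qquad\qquad \cB_i:=\frac{K^2\cap I^{i-2}}{K^2\cap I^{i}}. \]
\end{defn}

The bundle $\cB_i$ is drawn in Figure~\ref{fig:B}. It has the shape of the module $A\otimes A$ of \cite{BBT}, with $N$ in the role of $P_2^1$.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.65]
\node (t) at (0,4) {$(2,i-2)$};
\node (l) at (-3,2) {$(1,i-2)$};
\node (r) at (3,2) {$(2,i-1)$};
\node (b) at (0,0) {$(1,i-1)$};
\draw[blue,dashed,->] (t) -- (l);
\draw[blue,dashed,->] (t) -- (r);
\draw[blue,dashed,->] (l) -- (b);
\draw[blue,dashed,->] (r) -- (b);
\draw[red,->] (t) -- node[right] {$N$} (b);
\end{tikzpicture}
\caption{The four positions in $\cB_i$. The $X_\alpha$ respect the order shown by the dashed arrows.}
\label{fig:B}
\end{figure}

\begin{lem}\label{lem:blocks}
Both $\cA_j$ and $\cB_i$ are Margolis bundles, and
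\begin{align*}
\rk\TT(\cA_j)&=n_j, & \rk\MM(\cA_j)&=a_j,\\
\rk\TT(\cB_i)&=a_i, & \rk\MM(\cB_i)&=a_{i-1}+a_{i+1}.
\end{align*}
If $i\neq 0$ in $k$, then $\cB_i$ is inert.
\end{lem}

\begin{proof}
A fiber of $\cA_j$ has a basis consisting of the positions $(j+1,v)$ and $(j,v)$ with $v\geq 0$. There are $n_j$ vectors of the first kind, and $N$ carries them bijectively to the positions $(j,v)$ with $v\geq 1$. It kills the vectors of the second kind. Hence $N^2=0$, and the Margolis homology has position $(j,0)$ as a basis.

A fiber of $\cB_i$ has the four positions of Figure~\ref{fig:B} as a basis. Here $N$ carries $(2,i-2)$ bijectively to $(1,i-1)$ and kills the other three. The Margolis homology has the positions $(1,i-2)$ and $(2,i-1)$ as a basis, which gives the stated ranks. Finally, $\Ima N\subset\cB_i$ is the image of $K^1\cap I^{i-1}$. If $i\neq 0$ in $k$, it is killed by every $X_\alpha$ by Lemma~\ref{lem:collapse}.
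\end{proof}

\section{The rank of Margolis homology}\label{sec:margolis}

In this section $\GG$ is a Margolis bundle, and we write
\[ \TT=\TT(\GG),\qquad \MM=\MM(\GG),\qquad n=\rk\TT,\qquad b=\rk\MM. \]
We begin with the case $b=0$, which is elementary.

\begin{lem}\label{lem:acyclic}
If $b=0$, then $n=0$ in $k$. If in addition $\GG$ is inert, then $\GG=0$.
\end{lem}

\begin{proof}
Since $r\geq 2$, every regular function on $Y$ is a polynomial. Let $z$ act on $\GG$ as $N$. Lifting a local frame of $\TT$ shows that $\GG$ is locally free of rank $n$ over $\OO[z]/(z^2)$. Each $X_\alpha$ is linear over this ring, so it has a trace $f_\alpha+f'_\alpha z$, where $f_\alpha$ and $f'_\alpha$ are polynomials. The trace of $N=\sum x_\alpha X_\alpha$ is $nz$. Hence $n=\sum x_\alpha f'_\alpha$, and evaluation at the origin gives $n=0$ in $k$.

Suppose that $\GG$ is inert. Since $\Ker N=\Ima N$, each $X_\alpha$ induces a map $\TT\to\Ima N$. Composing it with the inverse of $N\colon\TT\to\Ima N$ gives an endomorphism $c_\alpha$ of $\TT$, and $\sum x_\alpha c_\alpha=\id$. The polynomial
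\[ D(x,y)=\det\Big(\sum_\alpha y_\alpha c_\alpha(x)\Big) \]
is homogeneous of degree $n$ in $y$ and satisfies $D(x,x)=1$. Thus $D(0,0)=1$, and the integer $n$ is zero.
\end{proof}

\begin{rem}\label{rem:elementary}
By Lemma~\ref{lem:blocks}, the first assertion applied to $\cA_j$ is Rickard's conjecture. The second assertion applied to $\cB_i$ is Suslin's conjecture.
\end{rem}

We now extend both assertions to the range $b\leq r-2$.

\subsection{Tensor powers}
Let $X_\alpha$ act on a tensor product of operator bundles as $X_\alpha\otimes 1+1\otimes X_\alpha$, on a dual as minus the transpose, and on $\OO$ as zero. Then permutations of tensor factors, evaluations and coevaluations are morphisms. Tensor products and duals preserve the condition $N=0$.

Let $\DD$ be the homotopy category of bounded complexes of operator bundles \emph{with $N=0$}, localized at the quasi-isomorphisms. A bounded acyclic complex of vector bundles is locally split, so it remains acyclic after tensoring. Therefore $\DD$ is a symmetric monoidal triangulated category, with unit $\OO$ and the Koszul sign rule.

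The operator $N$ vanishes on every term of the exact sequences
\begin{gather}
0\to\MM\to\GG/\Ima N\to\TT\to 0,\label{eq:ses1}\\
0\to\TT\xrightarrow{\,N\,}\Ker N\to\MM\to 0.\label{eq:ses2}
\end{gather}
Their connecting morphisms compose to a morphism in $\DD$,
\begin{equation}\label{eq:kappa}
\kappa(\GG)\colon\ \TT\xrightarrow{\;\delta\;}\MM[1]\longrightarrow\TT[2]=\OO[2]\otimes\TT.
\end{equation}

\begin{ex}\label{ex:U}
Let $\UU=\OO\otimes k[X_1,\dots,X_r]/(X_1,\dots,X_r)^2$. This is a Margolis bundle. The kernel of $N$ is $\OO^r=\bigoplus_\alpha\OO X_\alpha$, the top is $\OO$, and the Margolis homology is
\[ \LL:=\OO^r\big/\,\OO\cdot\textstyle\sum_\alpha x_\alpha X_\alpha. \]
We set $\chi:=\kappa(\UU)\colon\OO\to\OO[2]$.
\end{ex}

The next lemma says that $\kappa(\GG)$ depends only on the top of $\GG$. It is a version of the cohomology operator of the hypersurface $N=0$ \cite{Eisenbud}.

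\begin{lem}\label{lem:kappa}
For every Margolis bundle $\GG$, we have $\kappa(\GG)=\chi\otimes\id_{\TT}$.
\end{lem}

\begin{proof}
On $\GG'=\UU\otimes\TT$ the operator $N$ acts as $N\otimes 1$. So $\GG'$ is a Margolis bundle with top $\TT$, and $\kappa(\GG')=\chi\otimes\id_\TT$. Consider the fiber product
\[ \GG''=\GG\times_\TT\GG'. \]
It is an operator bundle with $N^2=0$. An element of $\GG''$ is killed by $N$ exactly when its image in $\TT$ is zero. Hence $\GG''$ is also a Margolis bundle with top $\TT$, and its projections to $\GG$ and $\GG'$ induce the identity of $\TT$. The sequences \eqref{eq:ses1} and \eqref{eq:ses2} are natural, so $\kappa(\GG)=\kappa(\GG'')=\kappa(\GG')$.
\end{proof}

\begin{lem}\label{lem:chi}
The morphism $\chi^{\otimes m}\colon\OO\to\OO[2m]$ is nonzero for $m\leq r-1$.
\end{lem}

\begin{proof}
Let $dx_1,\dots,dx_r$ be the basis dual to the basis $X_1,\dots,X_r$ of $\OO^r$. Then $\LL^*$ consists of the forms $\sum c_\alpha dx_\alpha$ with $\sum c_\alpha x_\alpha=0$. Put $\Lambda^q=\Lambda^q\LL^*$. If $\WW$ is an operator bundle with $N=0$, then
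\[ \theta(w)=\sum_\alpha dx_\alpha\otimes X_\alpha w \]
lies in $\Lambda^1\otimes\WW$. As the $X_\alpha$ commute, $C(\WW)=(\Lambda^\bullet\otimes\WW,\ \theta\wedge-)$ is a complex. The functor $C$ is exact, so by passing to total complexes and hypercohomology we get a cohomological functor $\mathbb{H}^*(Y,C(-))$ on $\DD$. When all $X_\alpha$ vanish on $\WW$, its value is $\bigoplus_{s,q}H^s(Y,\Lambda^q\otimes\WW)$.

We compute the effect of $\chi$ under this functor. For $\UU$, the sequence \eqref{eq:ses1} is split as a sequence of vector bundles by the section $1$. Moreover $\theta(1)$ is the canonical section $\iota$ of $\LL^*\otimes\LL$. So the first connecting map is, up to sign,
\[ \iota\wedge-\colon H^s(Y,\Lambda^q)\to H^s(Y,\Lambda^{q+1}\otimes\LL). \]
The sequence \eqref{eq:ses2} is $0\to\OO\to\OO^r\to\LL\to 0$, and all $X_\alpha$ vanish on it. So the second connecting map is, up to sign, the ordinary coboundary
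\[ H^s(Y,\Lambda^{q+1}\otimes\LL)\to H^{s+1}(Y,\Lambda^{q+1}). \]
It follows that $\chi$ acts on $H^s(Y,\Lambda^q)$ as the cup product with $\pm h$, where $h\in H^1(Y,\Lambda^1)$ is the coboundary of $\iota$. Since $\chi^{\otimes m}$ is a composite of $m$ shifts of $\chi$, up to sign, it sends $1\in H^0(Y,\OO)$ to $\pm h^m$.

It remains to see that $h^{r-1}\neq 0$. On the affine open set $x_\alpha\neq 0$, a lift of $\iota$ to $\Lambda^1\otimes\OO^r$ is $\sum_\gamma(dx_\gamma-x_\gamma\,dx_\alpha/x_\alpha)\otimes X_\gamma$. Hence $\pm h$ is represented by the \v{C}ech cocycle $h_{\alpha\beta}=dx_\beta/x_\beta-dx_\alpha/x_\alpha$, and $\pm h^{r-1}$ is represented by
\[ h_{12}\wedge h_{23}\wedge\dots\wedge h_{r-1,r}=\pm\frac{\omega}{x_1\cdots x_r}. \]
Here $\omega=\sum_\alpha(-1)^\alpha x_\alpha\,dx_1\wedge\dots\wedge\widehat{dx_\alpha}\wedge\dots\wedge dx_r$ trivializes $\Lambda^{r-1}$. The group $H^{r-1}(Y,\OO)$ has as a basis the Laurent monomials in which all exponents are negative, so this class is nonzero.
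\end{proof}

The following use of the symmetrizer is familiar from Kimura's nilpotence arguments \cite{Kimura}. It is also related to Benson's use of exterior and symmetric powers in \cite{Bone}.

\begin{prop}\label{prop:tensor}
If $b\leq r-2$, then $n(n+1)\cdots(n+b)=0$ in $k$.
\end{prop}

\begin{proof}
Let $m=b+1$, and let $S=\sum_{\sigma\in\Sigma_m}\sigma$. It acts naturally on the $m$-th tensor power of every object of $\DD$. By the sign rule, it acts on $\MM[1]^{\otimes m}$ as the antisymmetrizer of $\MM^{\otimes m}$. This is zero, because $\MM$ has rank less than $m$. With $\delta$ as in \eqref{eq:kappa}, we get
\[ \delta^{\otimes m}\circ S=S\circ\delta^{\otimes m}=0, \]
and therefore $\kappa(\GG)^{\otimes m}\circ S=0$. By Lemma~\ref{lem:kappa}, this says that
\[ \chi^{\otimes m}\otimes S\colon\ \OO\otimes\TT^{\otimes m}\longrightarrow\OO[2m]\otimes\TT^{\otimes m} \]
is zero. Tensor with the dual of $\TT^{\otimes m}$, and compose with coevaluation and evaluation. The result is
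\[ \tr\big(S\,|\,\TT^{\otimes m}\big)\cdot\chi^{\otimes m}=0. \]
A permutation with $c(\sigma)$ cycles has trace $n^{c(\sigma)}$ on $\TT^{\otimes m}$. Thus the trace of $S$ is the constant
\[ \sum_{\sigma\in\Sigma_m}n^{c(\sigma)}=n(n+1)\cdots(n+m-1). \]
Since $m\leq r-1$, it vanishes in $k$ by Lemma~\ref{lem:chi}.
\end{proof}

\subsection{Inert bundles}
Proposition~\ref{prop:tensor} gives no information when the characteristic divides $n$. For inert bundles we can replace the trace by a dimension count. The commutativity of the $X_\alpha$ enters through the next lemma.

\begin{lem}\label{lem:coefficients}
Let $V$ be a vector space of dimension $b+2$, and let $X_1,\dots,X_r$ be commuting operators which map $V$ into a hyperplane $V_1$. Let $N$ be a linear combination of them with kernel $V_1$, and let $e_0\in V\setminus V_1$. Then the set
\[ \big\{(\xi(X_1e),\dots,\xi(X_re)) \ :\ e\in e_0+V_1,\ \xi\in V^*,\ \xi(Ne_0)=1\big\}\subset\Aff^r \]
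has dimension at most $b$.
\end{lem}

\begin{proof}
Let $\mm\subset\End(V)$ be the span of the nonconstant monomials in the $X_\alpha$. Let $d\geq 1$ be the maximum of $\dim\mm e$ for $e\in e_0+V_1$, and let $H\subset e_0+V_1$ be the dense open subset where it is attained. The pairs $(e,\xi)$ form an irreducible variety, so it suffices to treat those with $e\in H$.

Sending $e$ to $\mathfrak{a}_e=\{z\in\mm: ze=0\}$ defines a morphism from $H$ to the Grassmannian of subspaces of codimension $d$ in $\mm$. Let $G$ be the closure of its image. Note that $e+\mm e\subset e_0+V_1$. If $e'\in e+\mm e$, then $\mathfrak{a}_e\subset\mathfrak{a}_{e'}$ by commutativity, with equality when $e,e'\in H$. So the fiber through $e$ contains a nonempty open subset of $e+\mm e$, which has dimension $d$. Hence
\[ \dim G\leq b+1-d. \]

The functional $\varphi(z)=\xi(ze)$ on $\mm$ vanishes on $\mathfrak{a}_e$ and satisfies $\varphi(N)=1$. For a given point of $G$, the functionals with these two properties form either the empty set or an affine space of dimension $d-1$. Thus all such $\varphi$ lie in a constructible subset of $\mm^*$ of dimension at most $(b+1-d)+(d-1)=b$. Evaluating them at $X_1,\dots,X_r$ proves the lemma.
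\end{proof}

Below, $H^*$ denotes \'etale cohomology with coefficients in $\mathbb{F}_\ell$, where $\ell$ is a prime invertible in $k$. We need three standard facts.

\begin{thm}[{\cite[Chapter VI, \S\S 4, 5, 7]{Milne}}]\label{thm:etale}
The following hold for varieties over $k$.
\begin{enumerate}
\item A Zariski locally trivial fibration whose fiber is an affine space induces an isomorphism on $H^*$.
\item If $F^\circ$ is the complement of the zero section in a vector bundle of rank $n\geq 1$ on a smooth variety $Z$, there is a long exact Gysin sequence
\[ \dots\to H^m(Z)\to H^m(F^\circ)\to H^{m+1-2n}(Z)\to H^{m+1}(Z)\to\cdots. \]
\item \textup{(Artin)} If $Z$ is affine, then $H^m(Z)=0$ for $m>\dim Z$.
\end{enumerate}
\end{thm}

Lazarsfeld \cite{Laz} bounded the dimension of a family of maps of constant rank, under an ampleness hypothesis, by exhibiting cohomology of high degree on an affine variety. We use the same idea, with the matrix coefficients of the $X_\alpha$ taking the place of ampleness.

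\begin{prop}\label{prop:inert}
If $\GG$ is inert and $n\geq 1$, then $b\geq r-1$.
\end{prop}

\begin{proof}
Consider the following varieties over $Y$:
\begin{align*}
U&=\{(x,e,\xi)\ :\ e\in\GG_x,\ \xi\in\GG_x^*,\ \xi(Ne)=1\},\\
B&=\{(x,\bar e,\bar\xi)\ :\ \bar e\in\TT_x,\ \bar\xi\in(\Ima N)_x^*,\ \bar\xi(N\bar e)=1\}.
\end{align*}
The filtration $\Ima N\subset\Ker N\subset\GG$ splits locally. So the projection $\pi\colon U\to B$ is locally trivial with fiber an affine space, and $\pi^*$ is an isomorphism on $H^*$. Since $N$ identifies $\TT$ with $\Ima N$, the map $B\to Y$ is locally trivial with fiber the affine quadric
\[ R_n=\{(v,w)\in\Aff^n\times\Aff^n\ :\ v\cdot w=1\}. \]
In particular $B\to Y$ is an affine morphism, and $\dim B=r+2n-1$.

We claim that
\begin{equation}\label{eq:top}
H^{2n+2r-2}(B)\neq 0.
\end{equation}
Forgetting $\bar\xi$ exhibits $B$ as a locally trivial fibration over $\TT^\circ$, the complement of the zero section in $\TT$, with fiber $\Aff^{n-1}$. The Gysin sequence over a point shows that $H^{2r-1}(Y)\neq 0$ and that $H^m(Y)=0$ for $m>2r-1$. The Gysin sequence of $\TT$ then shows that $H^{2n+2r-2}(\TT^\circ)$ surjects onto $H^{2r-1}(Y)$. This proves \eqref{eq:top}.

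The quadric $R_r$ maps to $Y$ by projection to the first factor. The variety $B\times_YR_r$ is affine over the affine variety $R_r$, so it is affine. Define
\[ f\colon U\to B\times_YR_r,\qquad f(x,e,\xi)=\big(\pi(x,e,\xi),\ (\xi(X_1e),\dots,\xi(X_re))\big). \]
This makes sense because $\sum x_\alpha\xi(X_\alpha e)=\xi(Ne)=1$. Let $Z$ be the closure of $f(U)$, which is again affine. Since $\pi$ factors through $Z$, the map $H^*(B)\to H^*(Z)$ is injective. By \eqref{eq:top} and Artin's theorem,
\begin{equation}\label{eq:lower}
\dim Z\geq 2n+2r-2.
\end{equation}

To bound $\dim Z$ from above, fix $(x,\bar e,\bar\xi)\in B$. Let $V'\subset\GG_x$ be the preimage of the line $k\bar e$, and let $V''\subset(\Ima N)_x$ be the kernel of $\bar\xi$. As $\GG$ is inert, the $X_\alpha$ kill $V''$ and map $V'$ into $(\Ker N)_x$. So they act on $V=V'/V''$, which has dimension $b+2$, and they map it into the hyperplane $V_1=(\Ker N)_x/V''$. This hyperplane is the kernel of $N$ on $V$, since $\bar\xi(N\bar e)=1$.

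If $(x,e,\xi)$ lies over $(x,\bar e,\bar\xi)$, then $e$ gives a point of a fixed coset $e_0+V_1$, and $\xi$ gives a functional on $V$ with $\xi(Ne_0)=1$. By Lemma~\ref{lem:coefficients}, every fiber of $f(U)\to B$ has dimension at most $b$. Since $f(U)$ is constructible,
\[ \dim Z=\dim f(U)\leq\dim B+b=r+2n-1+b. \]
Comparison with \eqref{eq:lower} gives $b\geq r-1$.
\end{proof}

\begin{thm}\label{thm:main}
Let $M$ be a module of constant Jordan type for $r$ commuting nilpotent operators, with $a_i$ blocks of length $i$.
\begin{enumerate}
\item If $i\geq 2$, $i\neq 0$ in $k$, and $a_i\neq 0$, then
\[ a_{i-1}+a_{i+1}\geq r-1. \]
\item If $j\geq 1$ and $a_j\leq r-2$, then
\[ n_j(n_j+1)\cdots(n_j+a_j)=0\quad\text{in }k. \]
\end{enumerate}
In particular, Conjectures~\ref{conj:S}, \ref{conj:CFP} and~\ref{conj:R} hold.
\end{thm}

\begin{proof}
In view of Lemma~\ref{lem:blocks}, part (1) is Proposition~\ref{prop:inert} for $\cB_i$, and part (2) is Proposition~\ref{prop:tensor} for $\cA_j$. Conjecture~\ref{conj:S} follows from (1), since $r-1\geq 1$. In Conjecture~\ref{conj:CFP} we have $a_2=1$ and, as $p\geq 5$, also $a_3=0$. So (1) with $i=2$ gives $a_1\geq r-1$. Conjecture~\ref{conj:R} is (2) with $a_j=0$.
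\end{proof}

\begin{ex}\label{ex:sharp}
Let $J$ be the radical of $kE$ and let $2\leq i\leq p$. The module $kE/J^i$ has constant Jordan type, with
\[ a_{i+1}=0,\qquad a_i=1,\qquad a_{i-1}=r-1. \]
So equality holds in (1) for every $r$ and every $1<i<p$. For $j=i-1$, the product in (2) is $r!$, which is nonzero when $r<p$. So $r-2$ cannot be replaced by $r-1$. The free module $kE$ shows that (1) fails for $i=p$.
\end{ex}

\begin{rem}
A module of constant Jordan type over a finite group, in the sense of \cite{CFP}, keeps its Jordan type on restriction to an elementary abelian $p$-subgroup. Hence Theorem~\ref{thm:main} holds for every finite group of $p$-rank $r\geq 2$.
\end{rem}

\section{Constant and generic Jordan types}\label{sec:types}

\subsection{Constant Jordan types with few blocks}
We use the following standard examples. For $r=2$, they are dual to modules with the equal images property of \cite{CFS}.

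\begin{lem}\label{lem:W}
Let $c_1,\dots,c_s$ be nonnegative integers with $c_l\geq r-1$ for all $l<s$. There is a module $W(c_1,\dots,c_s)$ of constant Jordan type $[s]^{c_s}\cdots[1]^{c_1}$ which is killed by all monomials of degree $s$ in the $X_\alpha$.
\end{lem}

\begin{proof}
For $1\leq l\leq s$, let $W_l$ be the space of polynomials in $z$ of degree less than $c_l+\dots+c_s$. On $\bigoplus_l W_l$, let $X_\alpha$ kill $W_1$, and let it map $W_l$ to $W_{l-1}$ by multiplication by $z^{\alpha-1}$ for $l\geq 2$. This is possible since $c_{l-1}\geq r-1$, and the operators commute. For $x\neq 0$, the map $N_x\colon W_l\to W_{l-1}$ is multiplication by a nonzero polynomial, so it is injective. Hence $\Ker N_x^l=W_1\oplus\dots\oplus W_l$, and there are exactly $\dim W_l$ blocks of length at least $l$.
\end{proof}

\begin{thm}\label{thm:zero}
Let $a_1,\dots,a_s$ be nonnegative integers with $a_s\neq 0$. Assume that the characteristic of $k$ is zero or greater than $a_1+\dots+a_s$. Then $[s]^{a_s}\cdots[1]^{a_1}$ is the type of a module of constant Jordan type for $r$ commuting nilpotent operators if and only if $a_j\geq r-1$ for all $j<s$.
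\end{thm}

\begin{proof}
For $j<s$ we have $0<n_j\leq n_j+a_j\leq a_1+\dots+a_s$. So the product in Theorem~\ref{thm:main}(2) is nonzero in $k$, and $a_j\geq r-1$. The converse is Lemma~\ref{lem:W}.
\end{proof}

For $kE$-modules we also have the Heller shift $\Omega$. The algebra $kE$ is free over each $k[N_x]/(N_x^p)$. Hence $\Omega$ preserves constant Jordan type, and it replaces each block $[i]$ of the stable type by $[p-i]$.

\begin{thm}\label{thm:class}
Let $E$ have rank $r\geq 2$, and let $a_1,\dots,a_{p-1}$ be nonnegative integers whose sum is less than $p$. There is a $kE$-module of stable constant Jordan type $[p-1]^{a_{p-1}}\cdots[1]^{a_1}$ if and only if there are integers $1\leq s\leq t\leq p-1$ such that
\[
\begin{cases}
a_l\geq r-1 & \text{for } 1\leq l<s \text{ and for } t<l\leq p-1,\\
a_l=0 & \text{for } s<l<t.
\end{cases}
\]
\end{thm}

\begin{proof}
Suppose that such a module exists. If $a_j\geq r-1$ for all $1\leq j\leq p-1$, take $s=t=1$. Otherwise, let $s$ and $t$ be the least and the greatest $j$ in this range with $a_j\leq r-2$. The first condition then holds, and the second needs proof only when $s<t$.

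By Theorem~\ref{thm:main}(2), each of the intervals $[n_s,n_{s-1}]$ and $[n_t,n_{t-1}]$ contains a multiple of $p$. Both lie in $[n_{p-1},n_0]$, and $n_0-n_{p-1}<p$. So they contain the same multiple $m$, and
\[ m\leq n_{t-1}\leq n_s\leq m. \]
Therefore $\sum_{s<l<t}a_l=n_s-n_{t-1}=0$.

Conversely, put $a'=a_t$ if $s<t$, and $a'=0$ if $s=t$. The modules $W(a_1,\dots,a_s)$ and $W(a_{p-1},\dots,a_{t+1},a')$ are killed by the monomials of degree $p$, so they are $kE$-modules. The sum
\[ W(a_1,\dots,a_s)\oplus\Omega W(a_{p-1},\dots,a_{t+1},a') \]
has the required stable type.
\end{proof}

\begin{ex}\label{ex:island}
The bound on the number of blocks cannot be raised. Let $r=2$ and $p\geq 5$. With respect to the grading of $kE$ by degree in the $X_\alpha$, the operator $N_x$ has one block in degrees $d,\dots,d+p-1$ for each $0\leq d\leq p-1$. So $J^{p-2}/J^{p+1}$ has constant Jordan type $[3]^{p-2}[2]^2$. This type has exactly $p$ blocks, and it is not of the form in Theorem~\ref{thm:class}.
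\end{ex}

When the rank is large compared with $p$, part (1) of Theorem~\ref{thm:main} gives more.

\begin{cor}\label{cor:few}
Let $p\geq 5$, and let $E$ have rank $r\geq 2$. The stable constant Jordan types of $kE$-modules with at most $r$ blocks are exactly
\[ [p-1]^c[1]^d\quad(c+d\leq r),\qquad [2][1]^{r-1},\qquad [p-1]^{r-1}[p-2]. \]
\end{cor}

\begin{proof}
These types are realized by sums of copies of $\Omega k$ and $k$, by $kE/J^2$, and by $J^2$.

Conversely, suppose that a length $i$ with $2\leq i\leq p-2$ occurs. By Theorem~\ref{thm:main}(1), there are exactly $r$ blocks. One of them has length $i$, and the others have length $i\pm 1$. Suppose that one of the others has length $i'$ with $2\leq i'\leq p-2$. Applying the same argument to $i'$ shows that the stable type is $[l+1][l]$, with $2\leq l\leq p-3$. Then $a_{l-1}=a_{l+2}=0$, so Theorem~\ref{thm:main}(2) shows that $p$ divides $n_{l-1}-n_{l+2}=2$. This is impossible. So the other blocks have length $1$ or $p-1$. Since $2\neq p-2$, we obtain one of the last two types.
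\end{proof}

\subsection{Generic Jordan types}
Now let $M$ be any module. On a dense open subset of $\mathbb{P}^{r-1}$, all powers of $N_x$ have their maximal rank. The Jordan type there is the \emph{generic Jordan type} of $M$. Let $\Gamma(M)\subset\mathbb{P}^{r-1}$ be the closed set on which the Jordan type is different. For $kE$-modules, this is the non-maximal support variety of \cite{FPS}.

\begin{cor}
Let $M$ have generic Jordan type with $a_i$ blocks of length $i$. Let $c$ be the codimension of $\Gamma(M)$ in $\mathbb{P}^{r-1}$, with $c=r$ if $\Gamma(M)$ is empty.
\begin{enumerate}
\item If $i\geq 2$, $i\neq 0$ in $k$, and $a_i\neq 0$, then $c\leq a_{i-1}+a_{i+1}+1$.
\item If $j\geq 1$ and $n_j(n_j+1)\cdots(n_j+a_j)\neq 0$ in $k$, then $c\leq a_j+1$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $c\geq 2$. A general linear subspace $\mathbb{P}^{c-1}\subset\mathbb{P}^{r-1}$ is disjoint from $\Gamma(M)$. It is spanned by $c$ linear combinations of the $X_\alpha$. With respect to these operators $M$ has constant Jordan type, equal to its generic type. Now apply Theorem~\ref{thm:main} with $c$ in place of $r$.
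\end{proof}

\end{document}
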